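\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\tW}{\tilde W}
\newcommand{\tH}{\tilde H}
\newcommand{\tS}{\tilde{\mathbb S}}
\newcommand{\bJ}{\mathbb J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ca}{\mathcal A}
\newcommand{\cb}{\mathcal B}
\newcommand{\cc}{\mathcal C}
\newcommand{\co}{\mathcal O}
\newcommand{\bq}{\mathbf q}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\begin{document}

\title[A closed formula for class polynomials]{A closed formula for class polynomials and a Bruhat decomposition of $\sigma$-conjugacy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{affine Deligne-Lusztig varieties, class polynomials, $\sigma$-conjugacy classes}
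\subjclass[2020]{20G25, 20C08, 14L05}

\begin{abstract}
We give a closed formula for the class polynomials of an affine Hecke algebra of any type in terms of those of its finite parabolic subalgebras. It is a sum of positive terms over subwords of one reduced expression. Its geometric counterpart is a decomposition of the loop group, indexed by the Iwahori-Weyl group, in which each piece lies in a single $\sigma$-conjugacy class. For every affine Deligne-Lusztig variety $X_w(b)$ in the affine flag variety, we deduce the virtual representation of the $\sigma$-centralizer on each weight of its cohomology, together with its nonemptiness, its dimension and the number of orbits of its top-dimensional components. We also show that the Kazhdan-Lusztig basis is positive along the Newton stratification.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{} Let $G$ be a quasi-split connected reductive group over a non-archimedean local field $F$. Let $L$ be the completed maximal unramified extension of $F$, with Frobenius $\sigma$. Let $I\subset G(L)$ be a $\sigma$-stable Iwahori subgroup and $\tW$ the Iwahori-Weyl group, on which $\sigma$ acts by an automorphism $\delta$. For $w\in\tW$ and $b\in G(L)$ one has the affine Deligne-Lusztig variety
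\[X_w(b)=\{gI\in G(L)/I;\ g^{-1}b\sigma(g)\in I\dot wI\}.\]
It carries an action of the $\sigma$-centralizer $\bJ_b$, and up to isomorphism it depends only on $w$ and the $\sigma$-conjugacy class $[b]$.

He \cite{He14} discovered that these varieties are governed by the cocenter of the affine Hecke algebra $\tH$. The cocenter has a basis indexed by the $\delta$-conjugacy classes $\co$ of $\tW$, and the coordinates $f_{w,\co}$ of $T_w$ are the \emph{class polynomials}. His ``dimension=degree'' theorem reads off the nonemptiness and the dimension of $X_w(b)$ from them. The class polynomials come from a recursion, each step of which requires a search in a conjugacy class. Their determination is singled out in \cite[\S6.2]{He14} as the remaining difficulty, and it is the subject of this paper.

\subsection{} Much is known under hypotheses on $w$ or $b$. For basic $b$, nonemptiness was settled in \cite{GHN}. Dimension formulas in the shrunken Weyl chambers are proved in \cite{He14,He21}, and for cordial elements in \cite{MV}. Class polynomials have been computed in type $\tilde A_2$ \cite{Ya}, for elements with finite Coxeter part \cite{HNY}, and under regularity assumptions \cite{Sch}. Sadhukhan \cite{Sa} counts components when the translation part of $w$ is deep enough, and describes the general nonemptiness and dimension problems as open.

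The closest earlier results are the descriptions of $\dim X_w(b)$ by folded galleries, due to G\"ortz, Haines, Kottwitz and Reuman \cite{GHKR1,GHKR2} and to Mili\'cevi\'c, Schwer and Thomas \cite{MST}. They do not give the class polynomials, and for general $b$ they involve a supremum over an infinite set.

\subsection{} Our formula rests on a rule that orients the walls of the apartment separately for each $y\in\tW$. Fix a generic point $o$ in the base alcove $\fa$. The isometry $y\sigma$ of the apartment has a linear part $A_y$, and it translates its subspace $V_y$ of minimal displacement by a vector $\nu_y$. Let $e_y$ be the projection of $o$ to $V_y$. Let $\fc_y$ be the alcove that one enters on leaving $e_y$ in the normal direction $(1-A_y^{-1})^{-1}(o-e_y)$. Write $\fc_y=z\fa$ with $z$ in the affine Weyl group, and put
\[y^\flat=z^{-1}y\,\delta(z).\]
The \emph{$y$-inner} side of a wall is the side containing $\fc_y-t\nu_y$ for all large $t$. The other side is \emph{$y$-outer}.

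Fix a reduced expression of $w$. A subword $\gamma$, with product $y=y(\gamma)$, defines a gallery from $\fa$ to $y\fa$ which is folded at the omitted letters. We call $\gamma$ \emph{admissible} if every fold takes place on the $y$-outer side of its wall. Thus each gallery is tested against the orientation defined by its own end point. Let $\Gamma(w)$ be the set of admissible subwords. Let $k(\gamma)$ be the number of folds, and $n(\gamma)$ the number of crossings from the $y$-outer to the $y$-inner side.

\begin{thmA}
For every $w\in\tW$,
\[T_w\equiv\sum_{\gamma\in\Gamma(w)}(v-v^{-1})^{k(\gamma)}\,T_{y(\gamma)^\flat}\mod[\tH,\tH]_\delta.\]
Each $y(\gamma)^\flat$ is a product $u_\gamma x_\gamma$, where $u_\gamma$ lies in a finite standard parabolic subgroup $W_{K_\gamma}$ and $x_\gamma$ is a straight element with $x_\gamma\delta(K_\gamma)x_\gamma^{-1}=K_\gamma$. For every $\delta$-conjugacy class $\co$,
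\[f_{w,\co}=\sum_{\gamma\in\Gamma(w)}(v-v^{-1})^{k(\gamma)}\sum_{D;\ Dx_\gamma\subset\co}f^{K_\gamma}_{u_\gamma,D}.\]
Here $D$ runs over the twisted conjugacy classes of $W_{K_\gamma}$, and the $f^{K_\gamma}_{u,D}$ are the class polynomials of its finite Hecke algebra.
\end{thmA}

We prove the congruence by lifting it to an identity in $\tH$, namely the expansion of $T_w$ in a new basis $\{E_y\}$.

\subsection{} The same orientations decompose the loop group. Let $I_y\subset G(L)$ be generated by the parahoric subgroup of the torus and by the affine root subgroups belonging to the $y$-inner half-apartments. Write $g\cdot_\sigma h=gh\sigma(g)^{-1}$, and let $\Gamma(w,b)$ be the set of $\gamma\in\Gamma(w)$ with $\dot y(\gamma)\in[b]$.

\begin{thmB}
For every $b\in G(L)$,
\[[b]=\bigsqcup_{y\in\tW;\ \dot y\in[b]}I\cdot_\sigma(I_y\dot y).\]
For every $w\in\tW$, the Newton stratum $I\dot wI\cap[b]$ is a disjoint union of irreducible constructible subsets $\cc_\gamma$, $\gamma\in\Gamma(w,b)$. Each $\cc_\gamma$ is stable under $\sigma$-conjugation by $I$ and has codimension $n(\gamma)$ in $I\dot wI$.
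\end{thmB}

\subsection{} Theorem A expresses the weight-graded Euler characteristic of $X_w(b)$, as a virtual representation of $\bJ_b$, through classical Deligne-Lusztig varieties. This is Theorem \ref{homology}. It also has the following consequence, in which $\bar\nu_b$ is the dominant Newton vector of $b$.

\begin{thmC}
Let $w\in\tW$ and $b\in G(L)$. Then $X_w(b)\neq\emptyset$ if and only if $\Gamma(w,b)\ne\emptyset$. In this case
\[\dim X_w(b)=\ell(w)-\langle\bar\nu_b,2\rho\rangle-\min_{\gamma\in\Gamma(w,b)}n(\gamma),\]
and the number of $\bJ_b$-orbits of top-dimensional irreducible components equals the number of $\gamma$ attaining the minimum.
\end{thmC}

In Section 7 we show that the Kazhdan-Lusztig basis expands positively in the basis $\{E_y\}$. It follows that each Newton stratum contributes a polynomial with nonnegative coefficients to the intersection Poincar\'e polynomial of an affine Schubert variety.

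\subsection{} The idea of the proofs is as follows. For $h\in G(L)$, apply the isometry $(h\sigma)^{-1}$ of the Bruhat-Tits building and then shrink towards $o$ by a factor $t/(1+t)$. The result is a contraction, so it has a unique fixed point. We sort the elements $h$ by the position of this point. For $t=0$ the procedure corresponds to the Bruhat decomposition. For large $t$ the fixed point is close to an axis of $h\sigma$ and detects the class $[h]$. In the Hecke algebra we let $t$ vary and check that nothing changes when a fixed point crosses a wall.

Several ingredients come from earlier work. Approximating a nonexpansive map by such contractions goes back to Browder \cite{Br}. The operators $1-y$ and their deformations occur in the tilings of Waldspurger \cite{Wa} and Meinrenken \cite{Me}, and our wall-crossing argument can be viewed as a Hecke algebra analogue of these tilings. The use of $V_y$ to produce straight elements is due to He and Nie \cite{HN}. For one fixed orientation, the calculus of Section 3 is standard \cite{De,Go,PRS}.

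\subsection{} We mention what is not done here. Theorem A takes the class polynomials of the finite parabolic subalgebras as input. They form a finite table for each root datum, and Theorems B and C do not need them. Theorem C gives the dimension as a minimum over an explicit finite set, which we do not simplify further. We determine neither the closures of the sets $\cc_\gamma$ nor individual cohomology groups.

\section{Group-theoretic data}

\subsection{}\label{BT} We keep the notation of the introduction. Groups that are not quasi-split reduce to the quasi-split case as in \cite[Section 2]{GHN}. Varieties are regarded as perfect schemes over the residue field of $L$, so that both characteristics are treated together.

Let $\cb$ be the reduced building of $G$ over $L$, with a metric invariant under $G(L)$ and $\sigma$. Let $S$ be a maximal $L$-split torus defined over $F$ and containing a maximal $F$-split torus. Let $T$ be its centralizer and $T_1$ the parahoric subgroup of $T(L)$. The apartment $\ca$ of $S$ contains a $\sigma$-stable alcove $\fa$. Alcoves are open. For an alcove $C\subset\ca$ let $I_C$ be its Iwahori subgroup, so that $I=I_{\fa}$. For an affine root $a$, the subgroup $U_a$ fixes the half-apartment $\{a\geqslant0\}$.

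We have $\tW=W_a\rtimes\Omega$, where $W_a$ acts simply transitively on the alcoves of $\ca$ and $\Omega$ stabilizes $\fa$. Let $\tS$ be the set of simple reflections. Write $d(C,C')$ for the number of walls separating two alcoves, so that $\ell(y)=d(\fa,y\fa)$. The following facts are part of Bruhat-Tits theory \cite{BT}.

(a) $\cb$ is a complete CAT(0) space, and each $I$-orbit in $\cb$ meets $\ca$ exactly once.

(b) $G(L)=\bigsqcup_{y\in\tW}I_C\,\dot y\,I_{C'}$ for any alcoves $C,C'\subset\ca$.

(c) An element of $I$ that fixes a point of $C$ lies in $I_C$.

\subsection{} Put $\xi=v-v^{-1}$. The algebra $\tH$ has a $\mathbb Z[v^{\pm1}]$-basis $\{T_w\}$, with $T_wT_{w'}=T_{ww'}$ when the lengths add and $T_s^2=\xi T_s+1$ for $s\in\tS$. We write $\equiv$ for congruence modulo the span $[\tH,\tH]_\delta$ of the elements $hh'-h'\delta(h)$.

By \cite[Theorem 6.7]{HN}, the elements $T_w$ with $w$ of minimal length $\ell(\co)$ in a $\delta$-conjugacy class $\co$ have a common image $T_\co$ in $\tH/[\tH,\tH]_\delta$, and the $T_\co$ form a basis. The class polynomials are defined by $T_w\equiv\sum_\co f_{w,\co}T_\co$. The same statements hold for finite Weyl groups with a diagram automorphism \cite{GP,GKP,He07}.

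\subsection{} An element $x$ is \emph{straight} if $\ell(x\delta(x)\cdots\delta^{j-1}(x))=j\ell(x)$ for all $j\geqslant1$. We call $w$ \emph{standard} if $w=ux$, where $K\subset\tS$ generates a finite group $W_K$, $u\in W_K$, and $x$ is straight, of minimal length in $W_Kx$, and satisfies $x\delta(K)x^{-1}=K$. Then $\delta_x=\operatorname{Ad}(x)\circ\delta$ is a diagram automorphism of $W_K$. We denote the class polynomials of $(W_K,\delta_x)$ by $f^K_{u,D}$.

We use three results of \cite{He14}. For the present generality see \cite{He16}, \cite{HZZ} and \cite[Sections 2 and 3]{HNY}. The first is \cite[Lemma 3.2, Theorem 3.5 and the proof of Theorem 4.8]{He14}.

\begin{thm}\label{standard}
Let $w=ux$ be standard. Then $I\dot wI\subset[\dot x]$, and
\[X_w(\dot x)\cong\bJ_{\dot x}\times^{P}X^K_u.\]
Here $P$ is the intersection of $\bJ_{\dot x}$ with the parahoric subgroup of type $K$, and $X^K_u$ is the classical Deligne-Lusztig variety attached to $u$ for the reductive quotient of this parahoric subgroup, with Frobenius $\operatorname{Ad}(\dot x)\circ\sigma$.
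\end{thm}

The second is the reduction of Deligne and Lusztig. See \cite[proof of Theorem 1.6]{DL}, \cite[Proposition 4.2]{He14} and \cite[Proposition 3.3.1]{HZZ}.

\begin{prop}\label{DL}
Let $w\in\tW$ and $s\in\tS$. The following hold $\bJ_b$-equivariantly, up to universal homeomorphism.

(1) If $\ell(sw\delta(s))=\ell(w)$, then $X_w(b)\cong X_{sw\delta(s)}(b)$.

(2) If $\ell(sw\delta(s))=\ell(w)-2$, then a closed subset of $X_w(b)$ is an $\mathbb A^1$-bundle over $X_{sw\delta(s)}(b)$. Its complement is an $\mathbb A^1$-bundle over $X_{sw}(b)$ with one section removed.
\end{prop}

The class $[\dot w]$ depends only on the $\delta$-conjugacy class $\co$ of $w$, and we denote it by $[\co]$. Put
\[F_{w,b}=\sum_{\co;\ [\co]=[b]}v^{\ell(w)+\ell(\co)}f_{w,\co}.\]
This is a polynomial in $\bq=v^2$. The third result is \cite[Theorem 6.1]{He14}, in the form given in \cite[\S3.2]{HNY}.

\begin{thm}\label{degree}
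We have $X_w(b)\ne\emptyset$ if and only if $F_{w,b}\neq0$. In this case $\dim X_w(b)=\deg_{\bq}F_{w,b}-\langle\bar\nu_b,2\rho\rangle$, and the leading coefficient of $F_{w,b}$ is the number of $\bJ_b$-orbits of top-dimensional irreducible components.
\end{thm}

\section{Fixed points in the apartment}

\subsection{}\label{curve} For $y\in\tW$ let $\phi_y$ be the isometry $p\mapsto y(\sigma(p))$ of $\ca$. Its linear part $A_y$ has finite order. There is a unique vector $\nu_y$ fixed by $A_y$ for which
\[V_y=\{p\in\ca;\ \phi_y(p)=p+\nu_y\}\]
is nonempty, and $V_y$ is an affine subspace with direction $\ker(1-A_y)$. A power of $\phi_y$ is a translation preserving the set of walls. Hence a positive integer multiple of $\nu_y$ is the vector of a translation in $W_a$.

Let $o\in\fa$, and let $e_y$ be its orthogonal projection to $V_y$. The operator $1-A_y^{-1}$ is invertible on the normal space of $V_y$. Let $d_y$ be the normal vector with $(1-A_y^{-1})d_y=o-e_y$.

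For real $t\geqslant0$, let $p_y(t)$ be the unique solution $p\in\ca$ of
\[\tag{a} p=\frac1{1+t}\,o+\frac t{1+t}\,\phi_y^{-1}(p).\]
Solving separately along $V_y$ and in the normal direction, we find
\[\tag{b} p_y(t)=e_y-t\nu_y+\bigl(1+t(1-A_y^{-1})\bigr)^{-1}(o-e_y).\]
So $p_y(t)$ is a rational function of $t$ and $p_y(0)=o$. The last term of (b) is $d_y/t+O(t^{-2})$ as $t\to\infty$.

The next lemma is the reason for choosing these curves.

\begin{lem}\label{side}
Let $r$ be the reflection in a wall $H$. Then either $p_y(t)=p_{ry}(t)\in H$, or $p_y(t)$ and $p_{ry}(t)$ lie strictly on the same side of $H$.
\end{lem}

Proof. Put $p=p_y(t)$ and $p'=p_{ry}(t)$. We have $\phi_{ry}^{-1}=\phi_y^{-1}r$. Subtracting the two equations (a) gives
\[(1+t)\,|p'-p|=t\,|r(p')-p|.\]
If $p$ or $p'$ lies on $H$, then $|r(p')-p|=|p'-p|$, and so $p=p'$. If they lay strictly on opposite sides, we would have $|r(p')-p|<|p'-p|$, which contradicts the equation. \qed

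\subsection{} We call $o$ \emph{generic} if the following conditions hold for all $y\in\tW$.

(G1) Every wall through $e_y$ contains $V_y$ and does not contain $e_y+d_y$.

(G2) For $t\geqslant0$ the point $p_y(t)$ lies on at most one wall, and on no wall if $t$ is an integer.

\begin{lem}
Almost every point of $\fa$ is generic.
\end{lem}

Proof. There are countably many $y$ and countably many walls. The map $o\mapsto(e_y,d_y)$ is an affine isomorphism from $\ca$ to the product of $V_y$ and its normal space. So (G1) fails only on countably many proper affine subspaces.

By \S\ref{curve}(a), we have $o=(1+t)p-t\phi_y^{-1}(p)$ for $p=p_y(t)$. The pairs $(t,p)$ forbidden by (G2) lie in countably many affine spaces of dimension less than $\dim\ca$. Their image under this polynomial map has measure zero. \qed

\subsection{} We fix a generic point $o$ for the rest of the paper. By (G1), the points $e_y+\epsilon d_y$ lie in a single alcove $\fc_y$ for small $\epsilon>0$. This defines $y^\flat$ and the $y$-inner sides as in the introduction.

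When $p_y(t)$ lies on no wall, let $C_y(t)$ be the alcove containing it. The phrase ``for $m\gg0$'' will mean ``for $m=j!$ with $j$ sufficiently large''. The bound may depend on finitely many given elements.

\begin{prop}\label{additive}
Let $y\in\tW$ and $m\gg0$. Write $C_y(m)=c\fa$ with $c\in W_a$. Then
\[C_y(m)=\fc_y-m\nu_y,\qquad c^{-1}y\delta(c)=y^\flat,\qquad \ell(c^{-1}y)=\ell(y^\flat)+\ell(c).\]
\end{prop}

Proof. The translation $\lambda$ by $-m\nu_y$ lies in $W_a$. By \S\ref{curve}(b) and (G1), we have $p_y(m)+m\nu_y\in\fc_y$. This gives the first equality. Since $A_y$ fixes $\nu_y$, we have $y\delta(\lambda)y^{-1}=\lambda$, which gives the second.

Put $C=C_y(m)$ and $p=p_y(m)$. The point $p$ lies on the segment from $o$ to $\phi_y^{-1}(p)$, and this segment meets each wall at most once. Hence
\[d(\fa,\phi_y^{-1}C)=d(\fa,C)+d(C,\phi_y^{-1}C).\]
The three terms are $\ell(c^{-1}y)$, $\ell(c)$ and $\ell(c^{-1}y\delta(c))$. \qed

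\medskip

Part (1) of the next proposition is \cite[Proposition 2.7]{HN}. We include the argument because part (2) uses it.

\begin{prop}\label{flat}
Let $y\in\tW$.

(1) The element $y^\flat$ is standard.

(2) Let $y^\flat=ux$, $u\in W_K$, be the decomposition constructed in the proof of (1). If $u'\in W_K$ has minimal length in its $\delta_x$-conjugacy class, then $u'x$ has minimal length in its $\delta$-conjugacy class in $\tW$.
\end{prop}

Proof. (1) Write $\fc_y=z\fa$ with $z\in W_a$. Put $V=V_{y^\flat}=z^{-1}V_y$, $\nu=\nu_{y^\flat}$ and $e=z^{-1}e_y$. Then $e$ lies in the closure of $\fa$. Let $K$ be the set of simple reflections fixing $e$, and let $\mathcal H$ be the set of walls through $e$. These are the reflecting walls of the finite group $W_K$. By (G1), they are also the walls containing $V$.

Write $y^\flat=ux$, with $u\in W_K$ and $x$ of minimal length in $W_Kx$. Then $\phi_x$ translates $V$ by $\nu$, so it permutes $\mathcal H$. No wall of $\mathcal H$ separates $\fa$ from $x\fa$. Thus $\phi_x$ preserves the chamber of $\mathcal H$ containing $\fa$, and $x\delta(K)x^{-1}=K$.

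The point $\phi_x^j(e)=e+j\nu$ lies in the closure of $\phi_x^j\fa$, and it lies on no wall outside $\mathcal H$. So the walls separating $\fa$ from $\phi_x^j\fa$ are exactly those which cross the segment $[e,e+j\nu]$ transversally. Their number is $j\ell(x)$. Hence $x$ is straight.

(2) Put $\phi=\phi_{u'x}$. We must show that $d(C,\phi C)\geqslant\ell(u')+\ell(x)$ for every alcove $C$. Choose $a\in W_K$ such that $C$ and $a\fa$ lie in the same chamber of $\mathcal H$. The number of walls in $\mathcal H$ separating $C$ from $\phi C$ is $\ell(a^{-1}u'\delta_x(a))\geqslant\ell(u')$.

Let $d'$ count the separating walls that are not parallel to $\nu$. These walls are not in $\mathcal H$, and $d'$ is a $\phi$-invariant pseudometric. As in (1), we have $d'(\fa,\phi^j\fa)=j\ell(x)$. Therefore
\[j\,d'(C,\phi C)\geqslant d'(C,\phi^jC)\geqslant j\ell(x)-2d'(\fa,C)\]
for all $j\geqslant 1$. It follows that $d'(C,\phi C)\geqslant\ell(x)$. \qed

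\section{Folded galleries}

\subsection{}\label{galleries} Fix a reduced expression $w=s_1\cdots s_l\tau$, with $s_i\in\tS$ and $\tau\in\Omega$. A \emph{subword} is a sequence $\gamma=(y_0,\dots,y_l)$ with $y_0=1$ and $y_i\in\{y_{i-1},y_{i-1}s_i\}$. Its product is $y(\gamma)=y_l\tau$, and $y(\gamma)\leqslant w$. Let $H_i$ be the wall between $y_{i-1}\fa$ and $y_{i-1}s_i\fa$. Step $i$ is a \emph{fold} if $y_i=y_{i-1}$, and a \emph{crossing} otherwise.

Let $C$ be an alcove. Let $\Gamma_C(w)$ be the set of subwords such that $H_i$ separates $y_{i-1}\fa$ from $C$ at every fold. Let $n_C(\gamma)$ be the number of crossings at which $H_i$ separates $y_{i-1}\fa$ from $C$.

Only finitely many walls occur as some $H_i$. Let $y=y(\gamma)$ and $C=C_y(m)$ with $m\gg0$. By Proposition \ref{additive}, $C$ lies on the $y$-inner side of all these walls. Therefore

(a) $\gamma\in\Gamma(w)$ if and only if $\gamma\in\Gamma_C(w)$, and $n(\gamma)=n_C(\gamma)$.

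The $n(\gamma)$ crossings towards $C$ lower the distance to $C$ by one, and the other crossings raise it by one. The total change is $d(C,y\fa)-d(C,\fa)=\ell(y^\flat)$, again by Proposition \ref{additive}. So
\[\tag{b}\ell(w)=\ell(y^\flat)+2n(\gamma)+k(\gamma).\]

\subsection{}\label{bases} For $C=c\fa$ with $c\in W_a$, put
\[T^C_y=T_{c^{-1}}^{-1}\,T_{c^{-1}y}.\]
For fixed $C$ these elements form a basis of $\tH$. Let $\pi^C_y$ be the projection onto the line spanned by $T_y^C$ with respect to this basis. We have $T_1^C=1$ and $T^C_yT_\tau=T^C_{y\tau}$ for $\tau\in\Omega$. For $s\in\tS$,
\[\tag{a} T^C_yT_s=\begin{cases}T^C_{ys},&\text{if }d(C,ys\fa)>d(C,y\fa);\\ T^C_{ys}+\xi T^C_y,&\text{otherwise.}\end{cases}\]

\begin{lem}\label{block}
(1) $T_w=\sum_{\gamma\in\Gamma_C(w)}\xi^{k(\gamma)}T^C_{y(\gamma)}$. In particular, $\pi_y^C(T_w)=0$ unless $y\leqslant w$.

(2) Let $C$ and $C'$ be adjacent alcoves, and let $r$ be the reflection exchanging them. Then $\pi^C_y+\pi^C_{ry}=\pi^{C'}_y+\pi^{C'}_{ry}$ for all $y\in\tW$.
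\end{lem}

Proof. Part (1) follows by applying (a) to $T_{s_1},\dots,T_{s_l}$ in turn.

For (2), write $C=c\fa$ and $C'=cs\fa$ with $s\in\tS$, so that $r=csc^{-1}$. Let $M_y$ be the span of $T_{c^{-1}y}$ and $T_{sc^{-1}y}$. The span of $T^C_y$ and $T^C_{ry}$ is $T_{c^{-1}}^{-1}M_y$, and the span of $T^{C'}_y$ and $T^{C'}_{ry}$ is $T_{sc^{-1}}^{-1}M_y$. These coincide, because $T_{sc^{-1}}=T_s^{\pm1}T_{c^{-1}}$ and $T_sM_y=M_y$. So $C$ and $C'$ define the same direct sum decomposition of $\tH$, indexed by the cosets $\{y,ry\}$. \qed

\medskip

The geometric form of Lemma \ref{block}(1) is Deodhar's decomposition \cite{De}. See also \cite[Section 6]{GHKR1}.

\begin{lem}\label{deodhar}
We have $I\dot wI/I=\bigsqcup_{\gamma\in\Gamma_C(w)}Z_\gamma$, where $Z_\gamma$ is an irreducible locally closed subset of codimension $n_C(\gamma)$. It is stable under $I\cap I_C$ and contained in $I_C\,\dot y(\gamma)I/I$.
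\end{lem}

Proof. A point of $I\dot wI/I$ is $g_l\dot\tau I$ for a unique sequence $I=g_0I,\dots,g_lI$ with $g_{i-1}^{-1}g_i\in I\dot s_iI$. Define $y_i$ by $g_i\in I_C\dot y_iI$, and let $Z_\gamma$ be the locus where $(y_i)=\gamma$.

Given $g_{i-1}I$, the possible $g_iI$ form an affine line. If $H_i$ does not separate $y_{i-1}\fa$ from $C$, all of them give a crossing. Otherwise exactly one gives a crossing and the others give a fold. So $Z_\gamma$ is empty unless $\gamma\in\Gamma_C(w)$. In that case it is an iterated fibration, with fiber a point at $n_C(\gamma)$ steps and fiber $\mathbb A^1$ or $\mathbb G_m$ at the other steps. \qed

\section{Class polynomials}

\subsection{} For each alcove $C$, the projections $\pi^C_y$ add up to the identity. The main point of the paper is that this remains true when each $y$ is given its own alcove.

\begin{thm}\label{identity}
For every integer $m\geqslant0$ and every $h\in\tH$,
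\[h=\sum_{y\in\tW}\pi_y^{C_y(m)}(h).\]
\end{thm}

Proof. We may take $h=T_w$. By Lemma \ref{block}(1), only the elements $y\leqslant w$ contribute. Call $t\in[0,m]$ critical if $p_y(t)$ lies on a wall for some $y\leqslant w$. Each curve $p_y([0,m])$ meets finitely many walls. It meets each of them at finitely many times, since $p_y$ is rational and $p_y(0)=o$. So there are finitely many critical values. By (G2), neither $0$ nor $m$ is critical.

For noncritical $t$, put
\[\Sigma(t)=\sum_{y\leqslant w}\pi_y^{C_y(t)}(T_w).\]
This function is locally constant, and $\Sigma(0)=T_w$. It remains to compare its values on the two sides of a critical value $t_0$.

If $p_y(t_0)$ lies on no wall, the term of $y$ is constant near $t_0$. Suppose that $p_y(t_0)$ lies on a wall $H$. By (G2) it lies on no other wall, so it is in the closure of exactly two alcoves $C$ and $C'$. Let $r$ be the reflection in $H$. By Lemma \ref{side}, $p_{ry}(t_0)=p_y(t_0)$. Thus the elements in question fall into disjoint pairs $\{y,ry\}$. If $ry\not\leqslant w$, we add its term to the sum; this term is zero.

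Let $t\ne t_0$ be close to $t_0$. By Lemma \ref{side} again, $p_y(t)$ and $p_{ry}(t)$ lie both in $C$ or both in $C'$. So the pair contributes $(\pi_y^C+\pi^C_{ry})(T_w)$ or $(\pi_y^{C'}+\pi^{C'}_{ry})(T_w)$. These are equal by Lemma \ref{block}(2). Hence $\Sigma(m)=\Sigma(0)$. \qed

\subsection{}\label{E} Let $y=s_1\cdots s_j\tau$ be a reduced expression. By \S\ref{bases}(a),
\[T^C_y=T_{s_1}^{\pm1}\cdots T_{s_j}^{\pm1}T_\tau,\]
where the $i$-th exponent is $-1$ exactly when the $i$-th wall of the gallery separates $\fa$ from $C$. Hence $T_y^{C_y(m)}$ is independent of $m$ for $m\gg0$. We denote it by $E_y$. It equals $T_y$ plus a combination of the $T_{y'}$ with $y'<y$. So the $E_y$ form a basis of $\tH$.

\begin{thm}\label{expansion}
(1) For every $w\in\tW$, we have $T_w=\sum_{\gamma\in\Gamma(w)}\xi^{k(\gamma)}E_{y(\gamma)}$ in $\tH$.

(2) For every $y\in\tW$ there is $c\in W_a$ with $E_y=T_{c^{-1}}^{-1}\,T_{y^\flat}\,\delta(T_{c^{-1}})$. In particular, $E_y\equiv T_{y^\flat}$.
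\end{thm}

Proof. (1) Take $m\gg0$. By Lemma \ref{block}(1) and \S\ref{galleries}(a), for each $y\leqslant w$ we have
\[\pi_y^{C_y(m)}(T_w)=\sum_{\gamma\in\Gamma(w);\ y(\gamma)=y}\xi^{k(\gamma)}E_y.\]
Now apply Theorem \ref{identity}.

(2) Take $c$ as in Proposition \ref{additive}. Then $c^{-1}y=y^\flat\delta(c^{-1})$, and the lengths add. So $T_{c^{-1}y}=T_{y^\flat}\delta(T_{c^{-1}})$. \qed

\subsection{}\label{proofA} We can now prove Theorem A. The congruence follows from Theorem \ref{expansion}, and $y^\flat=ux$ is standard by Proposition \ref{flat}(1).

Let $H_K$ be the Hecke algebra of $W_K$. For $h\in H_K$ we have $T_x\delta(h)=\delta_x(h)T_x$. So the map $h\mapsto hT_x$ sends $\delta_x$-commutators in $H_K$ to $\delta$-commutators in $\tH$. Choose an element $u_D$ of minimal length in each $\delta_x$-conjugacy class $D$ of $W_K$. Then
\[\tag{a}T_{y^\flat}=T_uT_x\equiv\sum_Df^K_{u,D}\,T_{u_Dx}.\]
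By Proposition \ref{flat}(2), the image of $T_{u_Dx}$ in the cocenter is $T_\co$, where $\co$ is the class containing $Dx$. This gives the formula for $f_{w,\co}$. \qed

\begin{rmk}
(1) The proof of Theorem \ref{expansion} uses only the action of $\tW$ and $\delta$ on $\ca$. It applies to Hecke algebras with $\delta$-invariant unequal parameters, if $\xi^{k(\gamma)}$ is replaced by the product of $v_{s_i}-v_{s_i}^{-1}$ over the folds.

(2) For a given $w$ it suffices that (G1) hold for all $y\leqslant w$, because the alcoves $\fc_y$ are then unchanged by a small perturbation of $o$. So one may compute with a rational point $o$.

(3) The coefficients in Lemma \ref{block}(1) are structure constants of $\tH$. By \cite[Theorem 7.2]{Lu}, $k(\gamma)$ is therefore at most the length of the longest element of the finite Weyl group.
\end{rmk}

\subsection{} We illustrate the formula in type $\tilde A_1$, with $\delta=1$. The walls are the integers and $\fa=(0,1)$. Let $s_0$ and $s_1$ be the reflections in $1$ and $0$. Let $w=(s_0s_1)^js_0$, the reflection in $j+1$.

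The subword without folds is admissible. It has $\fc_w=(j,j+1)$ and $n(\gamma)=j$, and $w^\flat$ is a simple reflection $s$. A single fold at step $i$ gives the translation $y$ by $2(i-j-1)$. This subword is admissible exactly when the $y$-inner side of the wall $i$ is its right side, which happens for $i\leqslant j$. Two successive folds impose incompatible conditions. Hence
\[T_w\equiv T_s+\xi\sum_{i=1}^jT_{(s_1s_0)^i}.\]
Theorem C gives the familiar value $\dim X_w(1)=j+1$.

\section{$\sigma$-conjugacy classes}

\subsection{} We now carry out the construction of \S\ref{curve} in the building. For $y\in\tW$ and an integer $m\geqslant1$, put
\[\cc_y(m)=I\cdot_\sigma(I_{C_y(m)}\dot y),\qquad \cc_y=I\cdot_\sigma(I_y\dot y).\]

\begin{prop}\label{partition}
Let $m\geqslant1$.

(1) $G(L)=\bigsqcup_{y\in\tW}\cc_y(m)$.

(2) Put $C=C_y(m)$ and $B=I\cap I_{\phi_y^{-1}C}$. Then $B\subset I_C$ and $\sigma(B)=I\cap\dot y^{-1}I_C\dot y$. Moreover, $\sigma$-conjugation gives a bijection
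\[I\times^B(I_C\dot y)\longrightarrow\cc_y(m).\]
\end{prop}

Proof. Let $h\in G(L)$. Consider the map $\cb\to\cb$ which sends $p$ to the point at fraction $m/(1+m)$ of the way from $o$ to $(h\sigma)^{-1}p$. By the CAT(0) inequality, it is Lipschitz with constant $m/(1+m)$. So it has a unique fixed point $p(h)$. Put $r(h)=(h\sigma)^{-1}p(h)$. Since $I$ fixes $o$, for $i\in I$ we have
\[\tag{a} p(i\cdot_\sigma h)=i\,p(h),\qquad r(i\cdot_\sigma h)=i\,r(h).\]
Put $r_y=\phi_y^{-1}(p_y(m))$. If $h\in I_{C_y(m)}\dot y$, then $(h\sigma)^{-1}p_y(m)=r_y$. By uniqueness of the fixed point,
\[\tag{b} p(h)=p_y(m)\quad\text{and}\quad r(h)=r_y\qquad\text{for }h\in I_{C_y(m)}\dot y.\]

We first show that the sets $\cc_y(m)$ cover $G(L)$. By (a) and \S\ref{BT}(a), we may assume that $r(h)\in\ca$. Then $p(h)\in\ca$, since it lies on the segment $[o,r(h)]$. Choose alcoves $C,C'\subset\ca$ whose closures contain $p(h)$ and $\sigma(r(h))$, respectively. By \S\ref{BT}(b), $h\in I_C\dot yI_{C'}$ for some $y$. As $h$ sends $\sigma(r(h))$ to $p(h)$, so does $\dot y$. Thus $p(h)$ solves \S\ref{curve}(a), and $p(h)=p_y(m)$. By (G2) this point lies on no wall. Hence $C=yC'=C_y(m)$ and $h\in I_C\dot y$.

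Now let $C$ and $B$ be as in (2). The group $B$ fixes the segment $[o,r_y]$, which contains $p_y(m)$. So $B\subset I_C$ by \S\ref{BT}(c). The formula for $\sigma(B)$ is immediate. It follows that $I_C\dot y$ is stable under $\sigma$-conjugation by $B$.

Finally, suppose that $h\in I_C\dot y$, $i\in I$ and $i\cdot_\sigma h\in I_{C_{y'}(m)}\dot y'$. By (a) and (b), $i\,r_y=r_{y'}$. Both points lie in $\ca$, so they are equal. Hence $i\in B$ and $p_y(m)=p_{y'}(m)$. Therefore $i\cdot_\sigma h$ lies in both $I_C\dot y$ and $I_C\dot y'$, and $y=y'$. This proves the disjointness in (1) and the injectivity in (2). \qed

\subsection{} Next we let $m$ tend to infinity. The proof of part (2) below is a successive approximation of the kind used for $P$-alcoves in \cite{GHKR2}.

\begin{lem}\label{limit}
Let $y\in\tW$.

(1) Each element of $\cc_y$ lies in $\cc_y(m)$ for $m\gg0$.

(2) For $m\gg0$, we have $\cc_y(m)\subset\cc_y$ and $\cc_y(m)\subset[\dot y]$.
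\end{lem}

Proof. (1) A given $y$-inner half-apartment contains $C_y(m)$ for $m\gg0$. So each generator of $I_y$, and hence each element of $I_y$, lies in $I_{C_y(m)}$ for $m\gg0$.

(2) Put $C=C_y(m)=c\fa$. By Proposition \ref{additive}, $I_C\dot y\subset\dot c\cdot_\sigma(I\dot y^\flat I)$. This set lies in a single $\sigma$-conjugacy class, by Proposition \ref{flat}(1) and Theorem \ref{standard}. So $\cc_y(m)\subset[\dot y]$.

For the other inclusion, write $\nu=\nu_y$. Let $N\subset G(L)$ be the unipotent group attached to the roots that are positive on $\nu$. Let $Q$ be the intersection of $I_C$ with the opposite parabolic subgroup. It is a closed subgroup, generated by $T_1$ and those $U_a\subset I_C$ for which the gradient of $a$ is nonpositive on $\nu$. Hence $Q\subset I_y$.

For an integer $j$, put $e_j=e_y-j\nu=\phi_y^{-j}(e_y)$, and let $N_j$ be the subgroup of $N$ fixing $e_j$. The $N_j$ decrease and form a basis of neighborhoods of $1$ in $N$. In particular, $N_m\subset I$ for $m\gg0$. The automorphism $\theta=\operatorname{Ad}(\dot y)\circ\sigma$ maps $N_{j+1}$ onto $N_j$.

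The point $e_m$ is in the closure of $C$, so $Q$ fixes $e_j$ for all $j\geqslant m$. By (G1), every wall through $e_m$ is parallel to $\nu$. Hence $N\cap I_C=N_m$, and the Iwahori factorization reads $I_C=QN_m$. It follows that

(a) for $j\geqslant m$, the set $QN_j$ is the subgroup of $I_C$ fixing $e_j$.

Let $h=gn\dot y$ with $g\in Q$ and $n\in N_j$, where $j\geqslant m$. Put $i_j=\theta^{-1}(n)\in N_{j+1}$. Then $i_j\cdot_\sigma h=i_jg\dot y$, and this lies in $QN_{j+1}\dot y$ by (a).

Start with any $h\in I_C\dot y$ and repeat this step for $j=m,m+1,\dots$. The products $i_j\cdots i_{m+1}i_m$ converge to an element $i\in N_m\subset I$. Since $Q$ is closed, $i\cdot_\sigma h\in Q\dot y\subset I_y\dot y$. \qed

\subsection{} We now prove Theorem B. The sets $\cc_y$ are pairwise disjoint, by Lemma \ref{limit}(1) and Proposition \ref{partition}(1). The two parts of Lemma \ref{limit} give $\cc_y\subset[\dot y]$.

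Fix $w$, and take $m\gg0$ with respect to all $y\leqslant w$. By Lemma \ref{deodhar}, $\cc_y(m)$ meets $I\dot wI$ only if $y\leqslant w$. So $I\dot wI$ is covered by the sets $\cc_y(m)\subset\cc_y$ with $y\leqslant w$. As $w$ is arbitrary, $G(L)=\bigsqcup_y\cc_y$. This proves the first assertion, and it shows that
\[I\dot wI\cap[b]=\bigsqcup_{y\leqslant w;\ \dot y\in[b]}I\dot wI\cap\cc_y(m).\]

Fix $y\leqslant w$, and let $C$ and $B$ be as in Proposition \ref{partition}(2). The map $I_C\dot y\to I_C\dot yI/I$ is a torsor under $\sigma(B)$. For $\gamma\in\Gamma(w)$ with $y(\gamma)=y$, let $Y_\gamma\subset I_C\dot y$ be the preimage of the set $Z_\gamma$ of Lemma \ref{deodhar}. It is stable under $\sigma$-conjugation by $B$, because $B\subset I\cap I_C$. Put
\[\cc_\gamma=I\cdot_\sigma Y_\gamma.\]
By Proposition \ref{partition}(2), Lemma \ref{deodhar} and \S\ref{galleries}(a), these sets partition $I\dot wI\cap\cc_y(m)$.

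As usual, constructibility and codimension refer to a quotient by a small congruence subgroup. Choose a $\sigma$-stable normal congruence subgroup $I'$ of $I$ contained in $B$. The group $B/I'$ is connected, since $B$ is generated by $T_1$ and affine root subgroups. Hence $I\times^B(Y_\gamma/I')$ is irreducible, of dimension
\[\dim I/B+\dim Z_\gamma+\dim\sigma(B)/I'=\ell(w)-n(\gamma)+\dim I/I'.\]
By Proposition \ref{partition}(2) it maps injectively to $I\dot wI/I'$, with image $\cc_\gamma/I'$. So this image is irreducible and constructible, of codimension $n(\gamma)$. \qed

\section{Affine Deligne-Lusztig varieties}

\subsection{}\label{count} Let $\Lambda_b$ be the linear form on the cocenter that sends $T_\co$ to $v^{\ell(\co)}$ if $[\co]=[b]$, and to $0$ otherwise. Then $F_{w,b}=v^{\ell(w)}\Lambda_b(T_w)$. The character $T_w\mapsto v^{\ell(w)}$ of $\tH$ factors through the cocenter, so it is the sum of the $\Lambda_b$ over all classes $[b]$.

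By Theorem \ref{standard}, every class $\co$ occurring in \S\ref{proofA}(a) satisfies $[\co]=[\dot x]=[\dot y]$. Hence
\[\tag{a}\Lambda_b(E_y)=\Lambda_b(T_{y^\flat})=\begin{cases}v^{\ell(y^\flat)},&\text{if }\dot y\in[b];\\0,&\text{otherwise.}\end{cases}\]
Combining this with Theorem \ref{expansion} and \S\ref{galleries}(b), we obtain the following formula.

\begin{thm}\label{points}
For all $w\in\tW$ and $b\in G(L)$,
\[F_{w,b}=\sum_{\gamma\in\Gamma(w,b)}(\bq-1)^{k(\gamma)}\,\bq^{\ell(w)-n(\gamma)-k(\gamma)}.\]
\end{thm}

The term of $\gamma$ is monic of degree $\ell(w)-n(\gamma)$. So Theorem C follows from Theorem \ref{degree}. \qed

\subsection{} We turn to cohomology, with coefficients in $\bar{\mathbb Q}_l$ for a prime $l$ different from the residue characteristic. The group $H^i_c(X_w(b))$ is the direct limit of the groups $H^i_c(U)$ over the quasi-compact open subsets $U$. It is a smooth representation of $\bJ_b$ with a $\bJ_b$-stable weight filtration. It is finitely generated. For standard $w$ this follows from Theorem \ref{standard}, and the general case follows by induction on $\ell(w)$ from Proposition \ref{DL} and \cite[Theorem 2.3]{He14}.

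Let $R(\bJ_b)$ be the Grothendieck group of finitely generated smooth representations. Put
\[\chi(X_w(b))=\sum_{i,j}(-1)^i\,[\operatorname{gr}^W_jH^i_c(X_w(b))]\,v^j\in R(\bJ_b)[v^{\pm1}],\]
and define $\chi(X^K_u)$ in the same way. For $\gamma\in\Gamma(w,b)$, the elements $b$ and $\dot x_\gamma$ are $\sigma$-conjugate. So Theorem \ref{standard} provides a compact open subgroup $P_\gamma\subset\bJ_b$, well defined up to conjugacy.

\begin{thm}\label{homology}
For all $w\in\tW$ and $b\in G(L)$,
\[\chi(X_w(b))=\sum_{\gamma\in\Gamma(w,b)}\bq^{n(\gamma)}(\bq-1)^{k(\gamma)}\ \text{\rm c-Ind}_{P_\gamma}^{\bJ_b}\,\chi(X^{K_\gamma}_{u_\gamma}).\]
\end{thm}

Proof. Define a linear map $\psi:\tH\to R(\bJ_b)[v^{\pm1}]$ by $\psi(T_w)=v^{-\ell(w)}\chi(X_w(b))$. Let $s\in\tS$ and $s'=\delta(s)$. Proposition \ref{DL} gives the following relations.

(a) If $\ell(sws')=\ell(w)$, then $\psi(T_w)=\psi(T_{sws'})$.

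(b) If $\ell(sws')=\ell(w)-2$, then $\psi(T_w)=\psi(T_{sws'})+\xi\psi(T_{sw})$.

We claim that $\psi(T_sT_w)=\psi(T_wT_{s'})$ for all $w$. If $\ell(sw)=\ell(ws')$, apply (a) to $sw$. If $sw>w>ws'$, apply (b) to $sw$. If $sw<w<ws'$, apply (b) to $ws'$ and (a) to $w$. This proves the claim.

By the claim and Theorem \ref{expansion}(2), $\psi(E_y)=\psi(T_{y^\flat})$. Now Theorem \ref{expansion}(1) and \S\ref{galleries}(b) give
\[\chi(X_w(b))=\sum_{\gamma\in\Gamma(w)}\bq^{n(\gamma)}(\bq-1)^{k(\gamma)}\chi(X_{y(\gamma)^\flat}(b)).\]
The terms on the right are evaluated by Theorem \ref{standard}. \qed

\section{Positivity of the Kazhdan-Lusztig basis}

\subsection{} Let $P_{y,w}\in\mathbb N[\bq]$ be the Kazhdan-Lusztig polynomials, and put
\[C'_w=\sum_{y\leqslant w}v^{\ell(y)-\ell(w)}P_{y,w}T_y.\]
We use the following known positivity property.

(a) For $z,w\in\tW$, the product $T_zC'_w$ lies in $\sum_{y}\mathbb N[v^{\pm1}]\,T_y$.

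It is due to Dyer and Lehrer \cite{DyL} for finite Weyl groups, to Grojnowski and Haiman \cite{GrH} for affine Weyl groups, and to Gobet \cite{Gob} for all Coxeter groups. It extends at once from $W_a$ to $\tW$.

\begin{thm}\label{KL}
Let $w\in\tW$.

(1) We have $C'_w=\sum_{y\leqslant w}Q_{y,w}E_y$, where $Q_{y,w}\in\mathbb N[v^{\pm1}]$ and $Q_{y,w}(1)=P_{y,w}(1)$.

(2) For every $b\in G(L)$,
\[\sum_{y\leqslant w}P_{y,w}F_{y,b}=\sum_{y\leqslant w;\ \dot y\in[b]}v^{\ell(w)+\ell(y^\flat)}Q_{y,w}.\]
In particular, this polynomial in $\bq$ has nonnegative coefficients.
\end{thm}

Proof. (1) Take $m\gg0$ and write $C_y(m)=c\fa$. By Theorem \ref{identity}, the coefficient of $E_y$ in $C'_w$ is the coefficient of $T_{c^{-1}y}$ in $T_{c^{-1}}C'_w$. It lies in $\mathbb N[v^{\pm1}]$ by (a). At $v=1$ the element $E_y$ specializes to $y$, so $Q_{y,w}(1)=P_{y,w}(1)$.

(2) Apply $v^{\ell(w)}\Lambda_b$ to (1) and use \S\ref{count}(a). \qed

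\begin{rmk}
The sum over all $[b]$ of the polynomials in (2) is $\sum_{y\leqslant w}P_{y,w}\bq^{\ell(y)}$, the intersection Poincar\'e polynomial of the Schubert variety of $w$. So the Newton stratification splits this polynomial into summands with nonnegative coefficients, although the individual $F_{y,b}$ can have coefficients of both signs.
\end{rmk}

\end{document}
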